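\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\db}{\bar\partial}
\newcommand{\im}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\title{A Pauli principle and Landau-level bounds for anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an exact Pauli principle for anyons: at most $d$ of them occupy a $d$-dimensional space of orbitals, once the orbitals are dressed with the fluxes of the other particles. It holds for ideal anyons of every non-bosonic statistics, and for flux tubes whose profile has a non-negative Fourier transform. We deduce energy lower bounds with explicit constants. They are exact for fermions and, in a magnetic field, for ideal anyons of any such statistics up to Haldane's critical filling. For dense extended anyons we obtain a Lieb-Thirring inequality with the optimal constant, and we derive magnetic Thomas-Fermi theory at fixed statistics. Without the Fourier condition this theory is false in general.
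\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The pressure of a Fermi gas comes from one exact fact: a $d$-dimensional space of orbitals holds at most $d$ particles. For anyons, lower bounds of the correct order are known, in the form of Lieb-Thirring inequalities for point fluxes~\cite{LunSol,LunSei} and for flux tubes~\cite{GirRou2}. They were found without an analogue of this fact, and they do not reduce to the true energy even when the anyons are fermions. This paper has two aims:
\begin{enumerate}
\item We prove such an analogue, as an operator inequality with the best constant. It gives explicit bounds on the energy of the anyon gas at all densities, among them a Berezin-Li-Yau inequality.
\item We find the optimal constant in the Lieb-Thirring inequality for dense extended anyons. The inequality of Girardot and Rougerie~\cite{GirRou2} was designed for the almost-fermionic limit~\cite{GirRou1}. The optimal one allows us to keep the statistics fixed, and to decide when the magnetic Thomas-Fermi theory of~\cite{LevLunRou} describes the many-body problem.
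\end{enumerate}
The same condition on the shape of the flux tubes governs both questions. We first describe the model and what is known about it.

\subsection{Ideal and extended anyons}

We work in the magnetic gauge, with fermionic wave functions, see~\cite{Lundholm} for background. The flux profile $\chi\ge0$ is radial, non-increasing, bounded and supported in the unit disk, with $\int\chi=1$. We set
\[
\chi_R=R^{-2}\chi(\cdot/R),\qquad w_R=\log|\cdot|*\chi_R,\qquad w_0=\log|\cdot|,\qquad \hat\chi(k)=\int\chi(x)e^{-\im k\cdot x}dx .
\]
The kinetic energy of $N$ anyons of radius $R\ge0$ and flux $2\pi\alpha\ge0$, in a constant external field $B=2\pi b$, is
\begin{equation}\label{eq:energy}
\cE^R_{\alpha,b}[\Psi]=\sum_{j=1}^N\int_{\R^{2N}}\Big|\Big(-\im\nabla_j+\pi b\,x_j^\perp+\alpha\sum_{k\ne j}\nabla^\perp w_R(x_j-x_k)\Big)\Psi\Big|^2 .
\end{equation}
Here $\Psi$ is antisymmetric and normalized, and $\rho_\Psi$ denotes its one-body density, $\int\rho_\Psi=N$. For $R=0$ we use the Friedrichs extension. In lower bounds on~\eqref{eq:energy} we may thus take $\Psi$ smooth with compact support, away from the diagonals if $R=0$. The infimum of~\eqref{eq:energy} over states supported in $\Omega^N$ is denoted by $E(N,\Omega,b)$.

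For $0\le\alpha\le1$ we write
\[
\theta=1-\alpha
\]
for the statistics parameter counted from the bosonic end. Up to a reflection of the plane, this range contains all ideal ($R=0$) abelian anyons.

We say that the flux is \emph{of positive type} if $R=0$, or if $\hat\chi\ge0$. The normalized convolution of the indicator function of a disk with itself is an example. The indicator function itself, used in~\cite{LarLun,GirRou2}, is not.

\subsection{Known exclusion bounds}

Lundholm and Solovej~\cite{LunSol} proved a Lieb-Thirring inequality for ideal anyons when $\theta$ is a fraction with odd numerator, and Larson and Lundholm~\cite{LarLun} improved its constant. Lundholm and Seiringer~\cite{LunSei} obtained
\begin{equation}\label{eq:LS}
\cE^0_{\alpha,0}[\Psi]\ge C\,\theta\int\rho_\Psi^2
\end{equation}
for all $\theta\in[0,1]$. Girardot and Rougerie~\cite{GirRou2} extended~\eqref{eq:LS} to disks of any radius. All these proofs reduce the problem to boxes containing a few particles, and a constant factor is lost in doing so. The actual ground state of the ideal gas is still unknown, see~\cite{Kom} for a recent discussion.

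In a strong field $b>0$, Haldane's exclusion statistics~\cite{Haldane,DasOuv} predicts that the lowest Landau level holds ideal anyons up to the density $b/\theta$. Density bounds of this kind are known for holomorphic wave functions~\cite{LieRouYng}. They say nothing about the energy of the other states.

\subsection{The Landau-level prediction}

Free fermions of density $\rho$ in a field $2\pi b>0$ have energy $2\pi J(\rho,b)$ per unit area, where
\begin{align}
J(\rho,b)&=b\rho+2b\sum_{n\ge1}(\rho-nb)_+=\max_{n\in\N_0}\big((2n+1)b\rho-n(n+1)b^2\big)\label{eq:J}\\
&=\rho^2+b^2\{\rho/b\}\big(1-\{\rho/b\}\big).\notag
\end{align}
The braces denote the fractional part, and the maximum is attained at $n=\lfloor\rho/b\rfloor$. We put $J(\rho,0)=\rho^2$.

Average-field theory~\cite{FetHanLau,CheWilWitHal} treats the anyons as free fermions in the total field $2\pi(b+\alpha\rho)$. At $b=0$ it predicts the energy density $2\pi c(\alpha)\rho^2$, with
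\[
c(\alpha)=J(1,\alpha)=1+\alpha^2\{\alpha^{-1}\}\big(1-\{\alpha^{-1}\}\big),\qquad c(0)=1 .
\]
This is the magnetic Thomas-Fermi theory of Levitt, Lundholm and Rougerie~\cite{LevLunRou}, who support it by heuristics and by numerics on a Hartree model. For extended anyons one expects it to hold when the tubes overlap many particles~\cite{Trugenberger}. It has been derived from~\eqref{eq:energy} only for $\alpha\sim N^{-1/2}$, where $c(\alpha)\to1$, and for $R=N^{-\eta}$ with $\eta<1/3$, see~\cite{GirRou1,GirRou2}.

\subsection{Main theorems}

Let $\Omega\subset\R^2$ be open and bounded, and let $S\subset L^\infty(\Omega)$ be a finite-dimensional space of orbitals. Given the positions of the other particles, let $P_j^S$ act in the variable $x_j$ as the orthogonal projection of $L^2(\Omega)$ onto the dressed space
\[
e^{-\alpha\sum_{k\ne j}w_R(x_j-x_k)}\,S .
\]
For ideal anyons the dressing is $\prod_{k\ne j}|x_j-x_k|^{-\alpha}$, the modulus of the holomorphic factor which attaches flux in composite fermion theory~\cite{Jain}. The operator $\sum_jP_j^S$ counts the anyons in $S$.

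\begin{theorem}[\textbf{Pauli principle for anyons}]\label{th:pauli}\mbox{}\\
Let the flux be of positive type, with $\alpha<1$ if $R=0$. For all $N$, $\Omega$ and $S$,
\begin{equation}\label{eq:pauli}
\sum_{j=1}^NP_j^S\le\dim S\qquad\text{on }L^2_{\rm asym}(\Omega^N).
\end{equation}
Conversely, if $R>0$ and $\hat\chi$ takes negative values, \eqref{eq:pauli} fails for $N=2$, $S=\C\cdot1$, and some $\Omega$ and $\alpha>0$.
\end{theorem}

Equality holds when $N=\dim S$, for a Slater determinant of $S$ multiplied by $\prod_{j<k}e^{-\alpha w_R(x_j-x_k)}$. Undressed orbitals obey~\eqref{eq:pauli} trivially, but they are unrelated to the energy. The dressed ones control it, as the next result shows.

\begin{theorem}[\textbf{Explicit energy bounds}]\label{th:bounds}\mbox{}\\
Let the flux be of positive type, $0\le\alpha\le1$ and $b\in\R$. Let $\Omega$ be a bounded simply connected domain.
\begin{enumerate}
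\item For all $N$, and all $t>0$ with $t\ge b$,
\begin{equation}\label{eq:finite}
E(N,\Omega,b)\ge2\pi bN+4\pi t\big(1+\theta(N-1)-t|\Omega|\big).
\end{equation}
In particular,
\begin{equation}\label{eq:LiYau}
E(N,\Omega,0)\ge\frac{\pi}{|\Omega|}\big(1+\theta(N-1)\big)^2 .
\end{equation}
\item If $|\partial\Omega|=0$ and $b=\beta N/|\Omega|$ with $\beta$ fixed, then
\begin{equation}\label{eq:thermo}
\liminf_{N\to\infty}\frac{|\Omega|\,E(N,\Omega,b)}{2\pi N^2}\ge\beta+\sup_{t>0,\ t\ge\beta}2t\sum_{n\ge1}\big(1-n(t+\alpha)\big)_+ .
\end{equation}
The radius $R\ge0$ may depend on $N$ in any way.
\end{enumerate}
\end{theorem}

By scaling, \eqref{eq:thermo} is a statement about the thermodynamic limit. We single out three consequences.

\emph{Zero field.} Keeping $m$ terms of the sum and optimizing in $t$, we see that the right side of~\eqref{eq:thermo} at $\beta=0$ is at least
\[
\sup_{m\ge1}\frac m{m+1}\Big(1-\frac{m+1}2\alpha\Big)_+^2\ \ge\ \max\Big\{\frac{\theta^2}2,\ 1-2\sqrt\alpha-\alpha\Big\}.
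\]
This tends to the exact Fermi value $1$ as $\alpha\to0$, uniformly in $R$.

\emph{Comparison with average-field theory.} For $\beta>0$, the choice $t=\beta$ gives
\[
\frac{\beta}{\beta+\alpha}\,J(1,\beta+\alpha).
\]
The average-field energy is thus a lower bound at every filling, once multiplied by the ratio of the external field to the total field. At $\alpha=0$ this is the exact energy of the Landau levels, as in~\cite{ErdLosVou}.

\emph{Haldane's exclusion.} With $t=b>0$, \eqref{eq:finite} says that each particle in excess of $b|\Omega|/\theta$ costs at least $2B\theta$ more than the lowest Landau level. For ideal anyons the threshold is optimal, see Remark~\ref{rem:laughlin}.

Our last result concerns the dense gas at $b=0$, for arbitrary $\alpha\ge0$. Let $V\ge0$ be continuous, with $V(x)\to\infty$ as $|x|\to\infty$. Define
\begin{align*}
E^V(N)&=\inf_\Psi\Big\{\cE^R_{\alpha,0}[\Psi]+N\int V\rho_\Psi\Big\},\\
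e^{\rm mTF}_\alpha&=\min\Big\{\int\big(2\pi c(\alpha)\nu^2+V\nu\big):\ \nu\ge0,\ \int\nu=1\Big\},
\end{align*}
and let $\nu^{\rm mTF}_\alpha$ be the minimizer of the second problem.

\begin{theorem}[\textbf{Optimal Lieb-Thirring inequality and Thomas-Fermi limit}]\label{th:dense}\mbox{}
\begin{enumerate}
\item If $\hat\chi\ge0$, then for all $R>0$, $0<\eps\le1$, $N$ and $\Psi$,
\begin{equation}\label{eq:LT}
\cE^R_{\alpha,0}[\Psi]\ge2\pi c(\alpha)(1-C\eps)\int(\chi_R*\rho_\Psi)^2-C\eps^{-10}\frac N{R^2}.
\end{equation}
The constant $C$ depends only on $\chi$ and on an upper bound for $\alpha$. For any profile, \eqref{eq:LT} holds with $c(\alpha)$ replaced by $1$.
\item Let $\alpha_N\to\alpha$ and $N^{-1/2}\ll R_N\ll1$. If $\hat\chi\ge0$, or if $\alpha\in\{0,1,\frac12,\frac13,\dots\}$, then
\[
\lim_{N\to\infty}N^{-2}E^V(N)=e^{\rm mTF}_\alpha .
\]
Moreover $N^{-1}\rho_{\Psi_N}\to\nu^{\rm mTF}_\alpha$ weakly as measures, for all states $\Psi_N$ of energy $E^V(N)+o(N^2)$. In all the other cases
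\[
\limsup_{N\to\infty}N^{-2}E^V(N)<e^{\rm mTF}_\alpha .
\]
\end{enumerate}
\end{theorem}

Part (2) shows that the constant in~\eqref{eq:LT} cannot be increased. For $\alpha_N\to0$ it gives the energy asymptotics of~\cite{GirRou1}, without external magnetic field, for all $\eta<1/2$. For disk-shaped tubes and generic $\alpha$ it shows that the average-field energy is wrong, because a density wave on the scale $R$ does better. The sign of a Fourier transform plays the same role for classical particles at high density~\cite{Suto}.

\begin{remark}[What remains open]\mbox{}\\
The bound~\eqref{eq:LiYau} is quadratic in $\theta$, so~\eqref{eq:LS} is better near bosons. One would like to have the lower bound $2\pi\theta N^2/|\Omega|$ for all $\theta$, which is the value suggested by average-field theory from the bosonic side~\cite{LarLun} and the Li-Yau bound~\cite{LiYau} at $\theta=1$. We do not prove this. We also make no claim about the Hartree model of~\cite{LevLunRou}, in which the field is not smeared.\hfill$\diamond$
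\end{remark}

\subsection{Strategy of proof}

Theorems~\ref{th:pauli} and~\ref{th:bounds} rest on three steps.
\begin{enumerate}
\item \textbf{A random weight.} The squared dressing factor is an average of product weights, over the exponential of a Gaussian field. For each realization the particles are free fermions. Distances to a fixed space are concave in the weight, so the Pauli principle survives the average.
\item \textbf{A one-body approximation theorem.} The kinetic energy is a weighted $\db$-energy, in which the other particles add positive curvature. We show that it controls the distance to spaces of polyanalytic functions. These spaces depend on the number of the other particles but not on their positions.
\item \textbf{Holomorphic multipliers.} They commute with $\db$ and provide any amount of additional curvature. This is how we reach zero field.
\end{enumerate}
The first step uses the classical Gaussian representation of a Coulomb gas, whose limit $R\to0$ is Kahane's multiplicative chaos~\cite{Kahane}. The second iterates H\"ormander's estimate~\cite{Hormander}, and the dimensions are counted as by Aharonov and Casher~\cite{AhaCas}.

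For Theorem~\ref{th:dense} we subdivide the plane until each square holds a large but bounded number of particles. This resembles the splitting algorithm of~\cite{LunSol}, but we apply it to each configuration instead of the mean density. In each square the field is nearly constant, and Landau-level asymptotics apply as in~\cite{LieSolYng}. The argument is organized as follows:
\[
\text{Section~\ref{sec:pauli}}\Rightarrow\text{Theorem~\ref{th:pauli}},\qquad
\text{Sections~\ref{sec:pauli} and~\ref{sec:bounds}}\Rightarrow\text{Theorem~\ref{th:bounds}},
\]
\[
\text{Appendix~\ref{sec:app} and Section~\ref{sec:dense}}\Rightarrow\text{Theorem~\ref{th:dense}}.
\]

\section{The Pauli principle}\label{sec:pauli}

We prove a stronger form of~\eqref{eq:pauli}, needed in the next section. It reduces to~\eqref{eq:pauli} when $v_0=1$.

\begin{proposition}[\textbf{Pauli principle with multipliers}]\label{pro:pauli}\mbox{}\\
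Let the flux be of positive type, with $\alpha<1$ if $R=0$. Let $(v_l)_{l\ge0}$ be measurable functions with $\sum_l|v_l|^2=1$ on $\Omega$. For all $\Psi\in L^2_{\rm asym}(\Omega^N)$,
\begin{equation}\label{eq:mult}
\sum_{j=1}^N\sum_l\big\|(1-P_j^S)\,v_l(x_j)\Psi\big\|^2\ge(N-\dim S)\|\Psi\|^2 .
\end{equation}
\end{proposition}

For $X=(x_1,\dots,x_N)$ we write
\[
W_R(X)=\prod_{j<k}e^{-2\alpha w_R(x_j-x_k)} .
\]

\begin{lemma}[\textbf{Average of product weights}]\label{lem:gauss}\mbox{}\\
Let $R>0$ and $\hat\chi\ge0$. For each $N$ there is a random continuous function $\xi:\R^2\to(0,\infty)$ such that $W_R(X)=\mathbb E\prod_j\xi(x_j)$ for all $X$.
\end{lemma}

\begin{proof}
Write $w=w_R$. If $\mu$ is a compactly supported complex measure of total mass zero, then
\begin{equation}\label{eq:cpd}
-\iint w(x-y)\,d\mu(x)\,d\bar\mu(y)=\frac1{2\pi}\int\frac{\hat\chi(Rk)}{|k|^2}|\hat\mu(k)|^2dk\ge0 .
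\end{equation}
Applied to combinations of the measures $\delta_x-\delta_0$, this shows that
\[
G(x,y)=2\alpha\big(w(x)+w(y)-w(x-y)-w(0)\big)
\]
is the covariance of a real centered Gaussian field $h$. We have
\[
\mathbb E|h(x)-h(y)|^2=4\alpha\big(w(x-y)-w(0)\big)\le C|x-y|^2,
\]
so $h$ has a continuous version. Finally,
\[
\log\mathbb E\,e^{\sum_jh(x_j)}=\frac12\sum_{j,k}G(x_j,x_k)=\log W_R(X)+\sum_jg(x_j),
\]
with $g=2\alpha Nw-\alpha(N+1)w(0)$. We take $\xi=e^{h-g}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:pauli}]
Write $\Psi=W_R^{1/2}F$, with $F$ antisymmetric. For a symmetric weight $W\ge0$ on $\Omega^N$, let
\[
\mathcal D(W)=N\sum_l\int_{\Omega^{N-1}}\Big(\inf_{u\in S}\int_\Omega|v_l(x)F(x,Y)-u(x)|^2\,W(x,Y)\,dx\Big)dY .
\]
The left side of~\eqref{eq:mult} is $\mathcal D(W_R)$. We claim that
\begin{equation}\label{eq:DW}
\mathcal D(W)\ge(N-\dim S)\int|F|^2W
\end{equation}
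for three kinds of weights in turn.

Let first $W=\prod_j\xi(x_j)$, with $\xi$ continuous and positive on $\overline\Omega$, and assume $\Phi=W^{1/2}F\in L^2$. Let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ onto $\xi^{1/2}S$, and let $K=\sum_l\bar v_l\Pi v_l$. Then
\[
\mathcal D(W)=\Big\langle\Phi,\sum_j(1-K_j)\Phi\Big\rangle,\qquad K\ge0,\qquad\Tr K=\dim S .
\]
Since $\Phi$ is antisymmetric, the usual Pauli principle gives $\langle\Phi,\sum_jK_j\Phi\rangle\le\|\Phi\|^2\Tr K$. This is~\eqref{eq:DW}.

Let next $W=W_R$ with $R>0$, and let $\xi$ be given by Lemma~\ref{lem:gauss}. Almost surely $\int|F|^2\prod_j\xi(x_j)<\infty$. The infimum of an expectation is at least the expectation of the infimum, so
\[
\mathcal D(W_R)\ge\mathbb E\,\mathcal D\Big(\prod_j\xi(x_j)\Big)\ge(N-\dim S)\,\mathbb E\int|F|^2\prod_j\xi(x_j)=(N-\dim S)\int|F|^2W_R .
\]

Let finally $W=W_0$, and pick any profile with $\hat\chi\ge0$. As the logarithm is subharmonic, $W_r$ increases to $W_0$ when $r\downarrow0$. Hence $\mathcal D(W_0)\ge\mathcal D(W_r)\ge(N-\dim S)\int|F|^2W_r$, and we conclude by monotone convergence.
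\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pauli}]
Only the converse remains. Its idea is that of Schoenberg's theorem~\cite{Schoenberg}. Assume~\eqref{eq:pauli} for $N=2$ and $S=\C\cdot1$, for all $\Omega$ and all $\alpha>0$. For $g\in C_c(\Omega)$ set
\[
\Phi_1=W_R^{1/2}g(x_2),\qquad\Phi_2=-W_R^{1/2}g(x_1),\qquad\Psi=\Phi_1+\Phi_2 .
\]
Then $\Psi$ is antisymmetric and $P_j^S\Phi_j=\Phi_j$, so that
\[
\|\Psi\|^2=\sum_j\langle P_j^S\Psi,\Phi_j\rangle\le\|\Psi\|\big(\|\Phi_1\|^2+\|\Phi_2\|^2\big)^{1/2}.
\]
Therefore $\operatorname{Re}\langle\Phi_1,\Phi_2\rangle\le0$, which reads $\iint e^{-2\alpha w_R(x-y)}g(x)\overline{g(y)}\ge0$. Take $\int g=0$, divide by $\alpha$ and let $\alpha\to0$. By the identity in~\eqref{eq:cpd},
\[
\int\hat\chi(Rk)\,|k|^{-2}|\hat g(k)|^2dk\ge0 .
\]
With $g=\Delta f$ we get $\int\hat\chi(Rk)|k|^2|\hat f(k)|^2dk\ge0$ for all $f\in C_c^\infty(\R^2)$. Hence $\hat\chi\ge0$.
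\end{proof}

\section{Energy bounds at all densities}\label{sec:bounds}

We identify $x=(x^1,x^2)$ with $z=x^1-\im x^2$, so that $\db=\frac12(\partial_1-\im\partial_2)$ and $\partial\db=\frac14\Delta$. For smooth real $\phi$ and $f\in C_c^\infty(\R^2)$, an integration by parts gives the standard identity
\begin{equation}\label{eq:bogo}
\int\big|(-\im\nabla+\nabla^\perp\phi)(e^{-\phi}f)\big|^2=4\int|\db f|^2e^{-2\phi}+\int\Delta\phi\,|f|^2e^{-2\phi}.
\end{equation}

\subsection{Approximation by polyanalytic functions}

It is convenient to work on the Riemann sphere. A function is \emph{smooth at infinity} if it is a smooth function of $1/z$ near $1/z=0$. We use the following vocabulary.
\begin{itemize}
\item A \emph{form} is a smooth real function $\sigma$ on $\C$ such that $|z|^4\sigma$ is smooth at infinity.
\item A \emph{metric} is a form $\lambda>0$ such that $|z|^4\lambda$ is positive at infinity. Then $\partial\db\log\lambda$ is a form.
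\item A \emph{weight of degree} $d$ is a smooth real function $\varphi$ such that $\varphi-d\log|z|^2$ is smooth at infinity.
\item For an integer $d$, $\Gamma_d$ is the space of smooth $f$ such that $z^{-d}f$ is smooth at infinity. These are the smooth sections of the line bundle $\mathcal O(d)$.
\end{itemize}
Given a metric $\lambda$, the operator $D=\lambda^{-1}\db$ maps $\Gamma_d$ to $\Gamma_{d+2}$. Its kernel consists of the polynomials in $z$ of degree at most $d$. For $d\ge-1$ the spaces
\[
S_n=\{f\in\Gamma_d:\ D^nf=0\}
\]
therefore satisfy
\begin{equation}\label{eq:dim}
\dim S_n\le\sum_{i=0}^{n-1}(d+2i+1)=n(d+n).
\end{equation}
They play the role of the first $n$ Landau levels, but they do not depend on any weight.

\begin{lemma}[\textbf{Iterated H\"ormander estimate}]\label{lem:jackson}\mbox{}\\
Let $\lambda$ be a metric and $\varphi$ a weight of integer degree $d\ge-1$. Assume that, for some $\kappa>0$ and $m\ge1$,
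\begin{equation}\label{eq:curv}
\partial\db(\varphi-n\log\lambda)\ge\kappa\lambda\qquad\text{for }n=1,\dots,m .
\end{equation}
Then for all $f\in\Gamma_d$,
\[
\int_\C|\db f|^2e^{-\varphi}\ge\kappa\sum_{n=1}^m\inf_{u\in S_n}\int_\C|f-u|^2\lambda e^{-\varphi}.
\]
\end{lemma}

\begin{proof}
We call $\Gamma_{d+2n}$ the level $n$, and give it the norm $\|f\|^2=\int|f|^2\lambda^{n+1}e^{-\varphi}$. With $\varphi_n=\varphi-n\log\lambda$, the adjoint of $D$ acts on level $n$ by $D^*g=-e^{\varphi_n}\partial(e^{-\varphi_n}g)$. Integration by parts on the sphere gives the Bochner-Kodaira identity
\[
\|D^*g\|^2=\int|\db g|^2e^{-\varphi_n}+\int(\partial\db\varphi_n)|g|^2e^{-\varphi_n}.
\]
By~\eqref{eq:curv}, on the levels $1,\dots,m$ we have
\begin{equation}\label{eq:hypo}
\|D^*g\|^2\ge\|Dg\|^2+\kappa\|g\|^2 .
\end{equation}
On each level let $\Pi_k$ be the orthogonal projection onto $\ker D^k$, with $\Pi_0=0$. These projections are nested, so they commute. On level $n$ put
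\[
A_n=\sum_{k=1}^{m-n}(1-\Pi_k).
\]
We show by downward induction on $n$ that
\begin{equation}\label{eq:ind}
\|Df\|^2\ge\kappa\langle f,A_nf\rangle\qquad\text{on level }n .
\end{equation}
The case $n=0$ is the lemma. The case $n=m$ is trivial, since $A_m=0$.

Let $n<m$, assume~\eqref{eq:ind} on level $n+1$, and set $A=1+A_{n+1}$. By~\eqref{eq:hypo},
\begin{equation}\label{eq:Dstar}
\|D^*g\|^2\ge\kappa\langle g,Ag\rangle\qquad\text{on level }n+1 .
\end{equation}
In particular $D^*$ is injective there. The operator $D$ is elliptic on a compact surface, so the Hodge decomposition applies. It shows that $D$ maps level $n$ onto level $n+1$, and that each $f$ on level $n$ can be written $f=\Pi_1f+D^*g$. Then
\[
\|D^*g\|^2=\langle Df,g\rangle\le\langle Df,A^{-1}Df\rangle^{1/2}\langle g,Ag\rangle^{1/2},
\]
and~\eqref{eq:Dstar} yields
\begin{equation}\label{eq:dual}
\kappa\|(1-\Pi_1)f\|^2\le\langle Df,A^{-1}Df\rangle .
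\end{equation}
Now fix $1\le k\le m-n$, and choose $u$ on level $n$ with $Du=\Pi_{k-1}Df$. Then $u\in\ker D^k$. Applying~\eqref{eq:dual} to $f-u$, we get
\[
\kappa\|(1-\Pi_k)f\|^2\le\kappa\|(1-\Pi_1)(f-u)\|^2\le\langle Df,(1-\Pi_{k-1})A^{-1}Df\rangle .
\]
We sum over $k$. On level $n+1$ we have $\sum_{k=1}^{m-n}(1-\Pi_{k-1})=A$, so the right sides add up to $\|Df\|^2$. This is~\eqref{eq:ind}.
\end{proof}

\subsection{The many-body estimate}

\begin{proposition}[\textbf{Filling $m$ levels}]\label{pro:levels}\mbox{}\\
Let $U$ be a bounded simply connected domain, and let $\lambda$ be a metric equal to $1$ near $\overline U$. There is a constant $C_\lambda$, depending only on $U$ and $\lambda$, with the following property. For a flux of positive type, all $m\ge1$, all $t>0$ with $t\ge b$, and all $\Psi$ supported in $U^N$,
\[
\cE^R_{\alpha,b}[\Psi]\ge2\pi bN+4\pi t\sum_{n=1}^m\Big(N-n\Big(t\int\lambda+\alpha(N-1)+(m-1)C_\lambda\Big)\Big).
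\]
\end{proposition}

\begin{proof}
We may assume that $R>0$ and that $\chi$ is smooth. Indeed, if $R=0$ then $\Psi$ vanishes near the diagonals. By Newton's theorem its energy does not change if we give the fluxes a small radius, with any profile. If $R>0$ we convolve $\chi$ with a radial mollifier whose Fourier transform is non-negative. The vector potentials then converge uniformly, and Proposition~\ref{pro:pauli} applies to the mollified profile.

\medskip\noindent\textbf{Step 1, the weight.} The form $\partial\db\log\lambda$ vanishes near $\overline U$. We can thus fix a form $\sigma\ge|\partial\db\log\lambda|$ which vanishes on $U$ and has $\int\sigma>0$. Let $s\ge m-1$ be the smallest number such that
\[
d:=t\int\lambda+\frac s\pi\int\sigma+\alpha(N-1)-2
\]
is an integer. Then $d\ge-1$. With $C_\lambda=1+\pi^{-1}\int\sigma$, the bound~\eqref{eq:dim} gives
\begin{equation}\label{eq:dim2}
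\dim S_n\le n\Big(t\int\lambda+\alpha(N-1)+(m-1)C_\lambda\Big),\qquad1\le n\le m .
\end{equation}
Solving Poisson's equation on the sphere, we find a weight $\psi$ of degree $t\int\lambda+\pi^{-1}s\int\sigma$ with
\[
\partial\db\psi=\pi t\lambda+s\sigma .
\]
For $Y=(y_1,\dots,y_{N-1})$ put $w_Y=\sum_kw_R(\cdot-y_k)$ and
\[
\varphi_Y=\psi+\log\lambda+2\alpha w_Y .
\]
This is a weight of degree $d$. Since $w_Y$ is subharmonic and $s\ge m-1$, it satisfies~\eqref{eq:curv} with $\kappa=\pi t$, whatever $Y$ is.

\medskip\noindent\textbf{Step 2, the multipliers.} The function $\psi-\pi t|z|^2$ is harmonic on the simply connected set $U$. It thus equals $2\operatorname{Re}H$ there, with $H$ holomorphic. The holomorphic functions
\[
s_l=e^{H}\,\frac{\big(\sqrt{\pi(t-b)}\,z\big)^l}{\sqrt{l!}},\qquad l\ge0,
\]
satisfy $\sum_l|s_l|^2e^{-\psi}=e^{-\pi b|z|^2}$ on $U$. In other words, the functions
\[
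v_l=s_l\,e^{(\pi b|z|^2-\psi)/2}
\]
satisfy $\sum_l|v_l|^2=1$ on $U$.

\medskip\noindent\textbf{Step 3, conclusion.} Freeze the positions $Y$ of all the particles but the $j$-th. Write
\[
\Psi=e^{-\pi b|z|^2/2-\alpha w_Y}f,\qquad f\in C_c^\infty(U).
\]
By~\eqref{eq:bogo}, the energy of particle $j$ is at least
\[
2\pi b\int|\Psi|^2dx_j+4\int|\db f|^2e^{-\pi b|z|^2-2\alpha w_Y}=2\pi b\int|\Psi|^2dx_j+4\sum_l\int|\db(s_lf)|^2e^{-\varphi_Y}.
\]
Here we used that $\lambda=1$ on $U$. We apply Lemma~\ref{lem:jackson} to each $s_lf\in\Gamma_d$, and keep only the integrals over $U$. There we have
\[
(s_lf-u)\,e^{-\varphi_Y/2}=v_l\Psi-e^{-\alpha w_Y}e^{-\psi/2}u .
\]
Let $\tilde S_n=e^{-\psi/2}S_n|_U$, a subspace of $L^\infty(U)$ which does not depend on $Y$. Integrating over $Y$ and summing over $j$, we obtain
\[
\cE^R_{\alpha,b}[\Psi]\ge2\pi bN+4\pi t\sum_{n=1}^m\sum_j\sum_l\big\|(1-P_j^{\tilde S_n})\,v_l(x_j)\Psi\big\|^2 .
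\]
The result follows from Proposition~\ref{pro:pauli} and~\eqref{eq:dim2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bounds}]
For (1), let $\Psi$ have compact support in $\Omega^N$. By the Riemann mapping theorem, it is supported in $U^N$ for some simply connected $U$ with $\overline U\subset\Omega$. Choose a metric equal to $1$ near $\overline U$, with $\int\lambda\le|\Omega|$. Proposition~\ref{pro:levels} with $m=1$ gives~\eqref{eq:finite}. Optimizing in $t$ at $b=0$ gives~\eqref{eq:LiYau}.

For (2), take $U=\Omega$ and a metric with $\int\lambda\le(1+\delta)|\Omega|$, which exists since $|\partial\Omega|=0$. Fix $t$, and let $m$ be the number of non-zero terms in the sum in~\eqref{eq:thermo}. If $m=0$, the bound $E\ge2\pi bN$ follows from~\eqref{eq:bogo}. Otherwise apply Proposition~\ref{pro:levels} with $tN/|\Omega|$ in place of $t$. Let $N\to\infty$ and then $\delta\to0$.
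\end{proof}

\begin{remark}[Optimality of the threshold]\label{rem:laughlin}\mbox{}\\
Let $R=0$ and $\beta>\theta>0$, and let $\Omega$ be the unit disk. Then~\eqref{eq:thermo} is an equality, both sides being equal to $\beta$. To see this, consider the Laughlin-type function
\[
\Psi=\prod_{j<k}(z_j-z_k)|z_j-z_k|^{-\alpha}\prod_je^{-\beta N|z_j|^2/2}\,\eta(x_j).
\]
The cut-off $\eta\in C_c^\infty(\Omega)$ equals $1$ on a disk $B(0,r)$ with $\sqrt{\theta/\beta}<r<1$. The function $\Psi$ is $O(|z_j-z_k|^\theta)$ near the diagonals, so it lies in the form domain. Under the probability density proportional to $\prod_{j<k}|z_j-z_k|^{2\theta}e^{-\beta N\sum_j|z_j|^2}$, all the points lie in $B(0,r)$ with probability tending to one~\cite{Ameur}. By~\eqref{eq:bogo}, the normalized energy of $\Psi$ is therefore $2\pi bN+o(N)$.\hfill$\diamond$
\end{remark}

\section{The dense gas}\label{sec:dense}

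In this section $b=0$. The dilation $\Psi\mapsto R^N\Psi(R\,\cdot)$ multiplies the energy by $R^2$ and sets the radius to $1$. We work in these units and write $\cE=\cE^1_{\alpha,0}$. The field $K=\nabla^\perp w_1$ is Lipschitz and odd, and equals $x^\perp/|x|^2$ for $|x|\ge1$. Constants $C$ depend only on $\chi$ and on an upper bound for $\alpha$.

We compare $\cE$ with $2\pi\cJ$, where
\[
\cJ[\rho]=\int J(\rho,\alpha\chi*\rho).
\]
The function $J$ is continuous, homogeneous of degree $2$ and convex in $\rho$. From~\eqref{eq:J} we also read
\begin{equation}\label{eq:Jprop}
\rho^2\le J\le(\rho+b)^2,\qquad|\partial_\rho J|\le2\rho+b,\qquad|\partial_bJ|\le\rho .
\end{equation}
Since $\chi$ is radial, monotone and bounded,
\begin{equation}\label{eq:omega}
\omega_\ell(x):=\sup_{|y|\le3\ell}|\chi(x+y)-\chi(x)|\qquad\text{satisfies}\qquad\|\omega_\ell\|_{L^1}\le C\ell\quad(\ell\le1).
\end{equation}
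Finally, let $a$ be a Lipschitz vector field on a square $Q$ of side $\ell$ and center $c_Q$, and let $\beta$ be a constant. Then
\begin{equation}\label{eq:gauge}
a=\pi\beta(x-c_Q)^\perp+\nabla\phi+r,\qquad|r|\le C\ell\,\|\curl a-2\pi\beta\|_{L^\infty(Q)},
\end{equation}
with $\phi$ Lipschitz. Indeed, take $r=\frac1{2\pi}\nabla^\perp w_0*\big(\mathbf 1_Q(\curl a-2\pi\beta)\big)$. What remains is bounded and curl-free on $Q$.

\subsection{Lower bound}

Let $0<\eps\le1/2$, and set
\[
M=\lceil\eps^{-3}\rceil,\qquad\ell_0=\eps^{5/2}.
\]
We call dyadic the squares obtained from the grid of mesh $\ell_0$ by repeated bisection. For almost every configuration $X$, let $Q_j(X)$ be the largest dyadic square which contains $x_j$ and at most $M$ points of $X$. Two such squares are equal or disjoint. We call them the occupied squares, and define
\[
\rho_X=\sum_j|Q_j(X)|^{-1}\mathbf 1_{Q_j(X)} .
\]

\begin{proposition}[\textbf{Reduction to a classical functional}]\label{pro:lower}\mbox{}\\
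For all $N$ and $\Psi$,
\[
\cE[\Psi]\ge2\pi(1-C\eps)\int\cJ[\rho_X]\,|\Psi(X)|^2dX-C\eps^{-10}N .
\]
\end{proposition}

\begin{proof}
Moving each $x_j$ inside $Q_j(X)$ does not change the number of points in any dyadic square containing some $Q_k(X)$. So it does not change the squares $Q_k(X)$. The cells $\prod_jQ_j(X)$ therefore tile $\R^{2N}$ up to a null set, and $\rho_X$ is the same function for all $X$ in a cell. We bound the energy on each cell separately.

\medskip\noindent\textbf{Step 1, one square.} Let $Q$ be an occupied square of side $\ell$, containing $n\le M$ particles. Freeze the other particles. Then $\Psi$ is an antisymmetric function on $Q^n$.

The vector potential created by the particles inside $Q$ is at most $CM\ell$. The others create a one-body potential $a$, with $\curl a=2\pi\alpha\sum_{x_k\notin Q}\chi(\cdot-x_k)$. For $x'\in Q$ put
\[
\beta(x')=\alpha\chi*\rho_X(x'),\qquad\delta(x')=\omega_{\ell_0}*\rho_X(x')+M .
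\]
All the squares have side at most $\ell_0$, so $|\curl a-2\pi\beta(x')|\le C\delta(x')$ on $Q$. We use~\eqref{eq:gauge}, gauge away $\nabla\phi$, and apply the Cauchy-Schwarz inequality. The energy of the $n$ particles, divided by the squared norm on $Q^n$, is then at least
\[
(1-\eps)\,\ell^{-2}\,\Sigma^{\rm Neu}_n\big(\ell^2\beta(x')\big)-C\eps^{-1}n\ell^2\delta(x')^2 ,
\]
with the eigenvalue sum $\Sigma^{\rm Neu}_n$ of Appendix~\ref{sec:app}. We insert Lemma~\ref{lem:landau} and average over $x'\in Q$. As $\rho_X=n/\ell^2$ on $Q$, this gives the lower bound
\begin{equation}\label{eq:square}
\int_Q\Big(2\pi J(\rho_X,\beta)-C\eps(\rho_X+\beta)^2-C\eps^{-1}M\delta^2\Big)-C\eps^{-5}|Q|^{-1},
\end{equation}
which depends only on the cell.

\medskip\noindent\textbf{Step 2, summation.} The occupied squares have total area at most $N\ell_0^2$. By Young's inequality and~\eqref{eq:omega},
\[
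\int(\rho_X+\beta)^2\le C\|\rho_X\|_2^2,\qquad\sum_Q\int_Q\delta^2\le C\ell_0^2\|\rho_X\|_2^2+2M^2\ell_0^2N .
\]
If an occupied square $Q$ has side smaller than $\ell_0$, its parent contains more than $M$ points. The dyadic maximal function $\rho_X^*$ is thus at least $M/(4|Q|)$ on $Q$. Doob's inequality $\|\rho_X^*\|_2\le2\|\rho_X\|_2$ gives
\[
\sum_Q|Q|^{-1}\le N\ell_0^{-2}+64M^{-2}\|\rho_X\|_2^2 .
\]
With our choice of $M$ and $\ell_0$, the sum of~\eqref{eq:square} over $Q$ is at least
\[
2\pi\cJ[\rho_X]-C\eps\|\rho_X\|_2^2-C\eps^{-10}N .
\]
We use $\|\rho_X\|_2^2\le\cJ[\rho_X]$ and sum over the cells.
\end{proof}

\subsection{Upper bound}

\begin{proposition}[\textbf{Trial states}]\label{pro:upper}\mbox{}\\
For $0<\eps\le1$ there is $\Lambda_\eps$ with the following property. Let $\Lambda\ge\Lambda_\eps$, and let $\Omega$ be a finite union of squares of the unit grid. Let $0\le\rho\le\Lambda\mathbf 1_\Omega$, with $\int\rho=N\in\N$. Then there is a state $\Psi$ supported in $\Omega^N$ such that
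\[
\cE[\Psi]\le2\pi\cJ[\rho]+C\eps\Lambda^2|\Omega| ,
\]
and $|\int_T(\rho_\Psi-\rho)|\le\eps\Lambda$ for each square $T$ of the unit grid.
\end{proposition}

\begin{proof}
Choose $\ell$ with $1/\ell\in\N$ such that $M:=\Lambda\ell^2\in[\eps^{-3},4\eps^{-3}]$. For large $\Lambda$ this is possible, and $M\ell\le1$. Cut $\Omega$ into squares $Q$ of side $\ell$, and choose integers $n_Q\ge0$ with
\[
\Big|n_Q-\int_Q\rho\Big|<1,\qquad\sum_Qn_Q=N .
\]
We will put $n_Q$ particles in $Q$. This gives the claim on the density, since $\ell^{-2}\le\eps\Lambda$.

\medskip\noindent\textbf{Step 1, the squares.} Put $\beta_Q=\alpha\chi*\rho(c_Q)$. Let $\Phi_Q$ be a Dirichlet ground state of $n_Q$ free fermions in $Q$, with vector potential $\pi\beta_Q(x-c_Q)^\perp$. Denote its energy by $E_Q$ and its density by $\rho_Q$. By Lemma~\ref{lem:landau},
\[
E_Q\le2\pi|Q|\,J(n_Q/|Q|,\beta_Q)+C\eps\Lambda^2|Q| .
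\]
We have $|\alpha\chi*\rho-\beta_Q|\le C\Lambda\ell$ on $Q$, by~\eqref{eq:omega}. Together with~\eqref{eq:Jprop} and Jensen's inequality, this gives
\begin{equation}\label{eq:sumEQ}
\sum_QE_Q\le2\pi\cJ[\rho]+C\eps\Lambda^2|\Omega| .
\end{equation}

\medskip\noindent\textbf{Step 2, the gauge.} Call two distinct squares far if their distance is at least $1$, and near otherwise. If $Q$ and $Q'$ are far, a branch of $\arg(x-y)$ is smooth on $Q\times Q'$. Its gradients in $x$ and $y$ are $K(x-y)$ and $K(y-x)$.

The near squares create on $Q$ the mean potential $a_Q=\alpha\sum_{Q'\text{ near }Q}K*\rho_{Q'}$. By~\eqref{eq:omega} and the choice of the $n_{Q'}$,
\[
|\curl a_Q-2\pi\beta_Q|\le C(\Lambda\ell+\ell^{-2}+M)\le C\ell^{-2}\qquad\text{on }Q .
\]
So~\eqref{eq:gauge} gives $a_Q=\pi\beta_Q(x-c_Q)^\perp+\nabla\phi_Q+r_Q$, with $|r_Q|\le C/\ell$.

Assign $n_Q$ labels to each square, and write $Q(j)$ for the square of particle $j$. Set
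\[
\tilde\Psi=e^{-\im\Theta}\prod_Q\Phi_Q,\qquad\Theta=\alpha\sum_{\substack{j<k\\Q(j),\,Q(k)\text{ far}}}\arg(x_j-x_k)+\sum_j\phi_{Q(j)}(x_j).
\]
We give consecutive labels to the particles of a square, and use one branch for each pair of squares. Then $\tilde\Psi$ is antisymmetric within each square. Different assignments of the labels have disjoint supports. Hence the normalized antisymmetrization $\Psi$ of $\tilde\Psi$ has the same energy and density as $\tilde\Psi$.

\medskip\noindent\textbf{Step 3, the fluctuations.} After removal of the phase, a particle $j$ in $Q$ feels the potential $\pi\beta_Q(x_j-c_Q)^\perp+F_j$, where
\[
F_j=r_Q(x_j)+\alpha\sum_{x_k\in Q}K(x_j-x_k)+\alpha\sum_{Q'\text{ near }Q}\Big(\sum_{x_k\in Q'}K(x_j-x_k)-K*\rho_{Q'}(x_j)\Big).
\]
The second term is at most $CM\ell$. Under the probability density $\prod_Q|\Phi_Q|^2$, and given $x_j$, the terms of the sum over $Q'$ are independent, centered and bounded by $CM\ell$. There are at most $C\ell^{-2}$ of them. Thus
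\[
\int|F_j|^2\prod_Q|\Phi_Q|^2\le C(\ell^{-2}+M^2)\le C\eps^3\Lambda .
\]
It follows that $\cE[\Psi]\le(1+\eps)\sum_QE_Q+C\eps^2\Lambda N$. We conclude by~\eqref{eq:sumEQ}, because $N\le\Lambda|\Omega|$ and $\cJ[\rho]\le C\Lambda^2|\Omega|$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{th:dense}}

\begin{proof}[Proof of part (1)]
We may assume that $\eps$ is small. For any profile,
\[
\cJ[\rho]\ge\|\rho\|_2^2\ge\|\chi*\rho\|_2^2 .
\]
If $\hat\chi\ge0$ and $\alpha>0$, then $\hat\chi\ge\hat\chi^2$, so that $\int\rho\,\chi*\rho\ge\|\chi*\rho\|_2^2$. Taking $n=\lfloor1/\alpha\rfloor$ in the maximum in~\eqref{eq:J}, we get
\[
\cJ[\rho]\ge(2n+1)\alpha\int\rho\,\chi*\rho-n(n+1)\alpha^2\|\chi*\rho\|_2^2\ge c(\alpha)\|\chi*\rho\|_2^2 .
\]
Next, by~\eqref{eq:omega},
\[
\Big\|\sum_j\chi(\cdot-x_j)-\chi*\rho_X\Big\|_2\le\|\omega_{\ell_0}*\rho_X\|_2\le C\eps\,\cJ[\rho_X]^{1/2}.
\]
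Therefore
\[
\cJ[\rho_X]\ge c(\alpha)(1-C\eps)\Big\|\sum_j\chi(\cdot-x_j)\Big\|_2^2 ,
\]
and for a general profile the same holds with $1$ in place of $c(\alpha)$. The expectation of $\sum_j\chi(\cdot-x_j)$ is $\chi*\rho_\Psi$. Proposition~\ref{pro:lower} and Jensen's inequality now give~\eqref{eq:LT} for $R=1$, and we scale back.
\end{proof}

\begin{proof}[Proof of part (2)]
We write $R=R_N$. The minimizer
\[
\nu=\nu_\alpha^{\rm mTF}=\frac{(\mu-V)_+}{4\pi c(\alpha)},
\]
where $\mu$ is fixed by the mass constraint, is continuous and has compact support.

\medskip\noindent\textbf{Upper bound.} Let $p\ge0$ be continuous and periodic, with mean value $\langle p\rangle=1$. In units where the radius is $1$, take
\[
\rho(y)=Z_N\,NR^2\,\nu(Ry)\,p(y),
\]
where $Z_N\to1$ ensures that $\int\rho=N$. Proposition~\ref{pro:upper} applies with $\Lambda$ of order $NR^2\to\infty$ and $|\Omega|$ of order $R^{-2}$. By the uniform continuity of $\nu$ and~\eqref{eq:Jprop}, the functional $\cJ$ with parameter $\alpha_N$ satisfies
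\[
\cJ[\rho]=N^2R^2\Big(\langle J(p,\alpha\chi*p)\rangle\int\nu^2+o(1)\Big).
\]
We scale back, let $N\to\infty$ and then $\eps\to0$. This gives
\begin{equation}\label{eq:limsup}
\limsup_{N\to\infty}N^{-2}E^V(N)\le2\pi\langle J(p,\alpha\chi*p)\rangle\int\nu^2+\int V\nu .
\end{equation}
For $p=1$ the right side is $e^{\rm mTF}_\alpha$.

Suppose now that $\hat\chi(k)<0$ for some $k$, and that $n<1/\alpha<n+1$ for some $n\in\N_0$. Take $p(y)=1+s\cos(k\cdot y)$. For small $s>0$, the ratio $p/(\alpha\chi*p)$ stays in $(n,n+1)$. So the maximum in~\eqref{eq:J} is attained at this $n$ everywhere, and
\[
\langle J(p,\alpha\chi*p)\rangle=c(\alpha)+\frac{s^2}2\Big((2n+1)\alpha\hat\chi(k)-n(n+1)\alpha^2\hat\chi(k)^2\Big)<c(\alpha).
\]
With~\eqref{eq:limsup}, this proves the strict inequality.

\medskip\noindent\textbf{Lower bound.} In the remaining cases $\hat\chi\ge0$ or $c(\alpha)=1$. Part (1) then applies with a constant that tends to $c(\alpha)$, since $c$ is continuous.

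Let $\Psi_N$ have energy $E^V(N)+o(N^2)$, and put $\nu_N=N^{-1}\rho_{\Psi_N}$. By the upper bound, $\int V\nu_N$ is bounded, so the sequence is tight. Along a subsequence, $\nu_N$ and $\chi_R*\nu_N$ converge weakly to the same probability measure $\nu_\infty$. Divide~\eqref{eq:LT} by $N^2$, use $NR^2\to\infty$ and lower semicontinuity, and let $\eps\to0$. We find that $\nu_\infty\in L^2$ and that, along this subsequence,
\[
\liminf_{N\to\infty}N^{-2}E^V(N)\ge\int\big(2\pi c(\alpha)\nu_\infty^2+V\nu_\infty\big)\ge e^{\rm mTF}_\alpha .
\]
The functional is strictly convex, so $\nu_\infty=\nu^{\rm mTF}_\alpha$. Hence the energies and the densities converge along the whole sequence.
\end{proof}

\appendix

\section{Eigenvalue sums in a constant field}\label{sec:app}

Let $h=(-\im\nabla+\pi b\,x^\perp)^2$. Denote by $\Sigma_n^{\rm Neu}(b)$ and $\Sigma_n^{\rm Dir}(b)$ the sums of its lowest $n$ Neumann and Dirichlet eigenvalues on the unit square $Q_0$. The following estimate is of a standard type, compare~\cite{ErdLosVou,LieSolYng}. We prove it because we need uniformity in $b$.

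\begin{lemma}[\textbf{Filling Landau levels in a square}]\label{lem:landau}\mbox{}\\
For all $b\ge0$, $n\ge1$ and $0<\eps\le1$, and for both boundary conditions,
\[
\big|\Sigma_n(b)-2\pi J(n,b)\big|\le C\eps(n+b)^2+C\eps^{-5}.
\]
\end{lemma}

\begin{proof}
By continuity we may take $b>0$. Adjusting $C$, we may assume that $1/\eps$ is an integer larger than $8$. On $\R^2$ the operator $h$ has the eigenvalues $2\pi(2i+1)b$, $i\ge0$. The kernels of the corresponding projections $\Pi_i$ equal $b$ on the diagonal. Choose Lipschitz functions with
\[
\eta_1^2+\eta_2^2=1\ \text{ on }Q_0,\qquad|\nabla\eta_1|+|\nabla\eta_2|\le C/\eps,
\]
such that $\eta_1=0$ on $\partial Q_0$, and $\eta_2=0$ outside the strip of width $\eps$ along $\partial Q_0$. Since $\Sigma_n^{\rm Neu}\le\Sigma_n^{\rm Dir}$, two bounds suffice.

\medskip\noindent\textbf{Dirichlet upper bound.} Put $n'=n/\int\eta_1^2\le(1+C\eps)n$. Let $\Gamma=\sum_if_i\Pi_i$, with $0\le f_i\le1$, fill the lowest levels up to the density $n'$. Then $\gamma=\eta_1\Gamma\eta_1$ satisfies $0\le\gamma\le1$ and $\Tr\gamma=n$. The IMS formula gives
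\[
\Tr h\gamma=2\pi J(n',b)\int\eta_1^2+n'\int|\nabla\eta_1|^2\le2\pi J(n,b)+C\eps(n+b)^2+Cn/\eps .
\]

\medskip\noindent\textbf{Neumann lower bound.} Put $k=\lfloor n/b\rfloor$ and $\mu=2\pi(2k+1)b$, so that $2\pi b\le\mu\le2\pi(2n+b)$. Let $\gamma$ be the projection onto the lowest $n$ Neumann eigenfunctions. By the IMS formula,
\[
\Tr(h-\mu)\gamma\ge\Tr(h-\mu)\eta_1\gamma\eta_1+\Tr(h-\mu)\eta_2\gamma\eta_2-Cn\eps^{-2}.
\]
The operator $\eta_1\gamma\eta_1$ extends by zero to $\R^2$, and $0\le\eta_1\gamma\eta_1\le\mathbf 1_{Q_0}$. So the first term is at least
\[
-b\sum_{i<k}\big(\mu-2\pi(2i+1)b\big)=-2\pi k(k+1)b^2 .
\]
For the second term, tile the strip with squares of side $s=\eps/\lceil\eps\sqrt\mu\rceil\le\mu^{-1/2}$. There are at most $8(\eps^{-1}+\eps\mu)$ of them. On each, after a change of gauge, the vector potential is at most $\pi bs\le\sqrt\mu/2$. Its second Neumann eigenvalue is thus at least $\pi^2/(2s^2)-\mu/4>\mu$. By Neumann bracketing, the second term is at least $-8\mu(\eps^{-1}+\eps\mu)$.

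Since $\mu n-2\pi k(k+1)b^2=2\pi J(n,b)$, we have shown that
\[
\Sigma_n^{\rm Neu}(b)\ge2\pi J(n,b)-C\big(n\eps^{-2}+\mu\eps^{-1}+\eps\mu^2\big).
\]
Both bounds take the stated form, because $x\eps^{-2}\le\eps x^2+\eps^{-5}$ for all $x\ge0$.
\end{proof}

\end{document}
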